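\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{ex}[dfn]{Example}

\title{Decidability of integer addition with linear recurrence predicates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We expand the additive group of the integers by the value sets of finitely many linear recurrence sequences, none of which has a root of unity as a repeated eigenvalue. We show that the first-order theory of this structure is decidable if and only if no repeated eigenvalue has a power which is a rational integer or a quadratic unit.

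In particular, the theory of $(\ZZ,+,0,1,2^\NN,3^\NN)$ is decidable, whereas already the existential theory of $(\ZZ,+,0,1,\{n2^n\mid n\in\NN\})$ is undecidable.

The decision procedure relies on a height bound which was recently derived from OpenAI's work on Vojta's conjecture. The undecidability proof needs only classical results.
\end{abstract}

\section{Introduction}

The first-order theory of the integers with addition and order is decidable, and it is an old question which sets can be added without losing this property. The powers of a fixed integer can be added~\cite{semenov}. The powers of two multiplicatively independent integers cannot, as Hieronymi and Schulz~\cite{hs} have shown, although the existential fragment remains decidable~\cite{klnow}.

Without the order, the situation is different. Poizat~\cite{poizat} and Palac\'in and Sklinos~\cite{ps} proved that $(\ZZ,+,2^\NN)$ is superstable. Conant~\cite{conant} extended this to subsets of finitely generated multiplicative monoids. Conant and Laskowski~\cite{cl} proved it for the value set of any linear recurrence sequence in which no repeated eigenvalue is a root of unity. Decidability was obtained by Lambotte and Point~\cite{lp} for a single sequence with suitably regular growth. For general recurrences, and already for $(\ZZ,+,2^\NN,3^\NN)$, it has to our knowledge remained open. The stability proofs use ineffective finiteness theorems for exponential equations~\cite{laurent,ss}, and the question whether $0$ belongs to a value set is already the Skolem problem.

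In December 2026, the Skolem problem was shown to be decidable in several works~\cite{baccetti,jh,kravatskiy} which build on OpenAI's work on Vojta's conjecture~\cite{openai}. Appendix~A of~\cite{kravatskiy} describes further proofs by Alp\"oge, Anonymous and Claude and by Goel, who also considers equations in several indices. One might now expect that all structures of Conant and Laskowski have a decidable theory.

We show that this is false, and we determine which of them do, for any finite number of sequences. The answer depends only on the rank of the multiplicative group generated by the conjugates of a repeated eigenvalue. Rank zero is the excluded case of a root of unity. If all these ranks are at least two, and in particular if there are no repeated eigenvalues, the theory is decidable. If one of them equals one, the existential theory is undecidable.

The only recent result we use is a height bound from~\cite{baccetti}, quoted in Section~\ref{sec:prelim}. For sequences without repeated eigenvalues, decidability follows from it by standard model theory. Most of the work concerns repeated eigenvalues. In Section~\ref{sec:equations} we solve linear equations when the ranks are at least two. In Section~\ref{sec:rankone} we encode Hilbert's tenth problem using an eigenvalue of rank one. The two parts are combined in Section~\ref{sec:decidability}.

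\section{Preliminaries}\label{sec:prelim}

We write $\NN=\{0,1,2,\dots\}$. A \emph{Presburger set} is a subset of $\NN^k$ definable in $(\NN,+,<,0,1)$, and computing such a set means computing a defining formula. A vanishing sum is \emph{minimal} if no proper non-empty subsum vanishes. Every vanishing sum can be partitioned into minimal ones.

\subsection{Linear recurrence sequences}\label{sec:lrs}

Let $u\colon\NN\to\ZZ$ satisfy a linear recurrence with constant coefficients. Its monic minimal polynomial lies in $\ZZ[X]$. The non-zero roots of this polynomial are the \emph{eigenvalues} of $u$. For all $n$ from some computable $n_0$ on we have
\[ u(n)=\sum_\lambda P_\lambda(n)\lambda^n \]
with non-zero polynomials $P_\lambda$. The eigenvalue $\lambda$ is \emph{repeated} if $P_\lambda$ is not constant.

\begin{dfn}
The \emph{rank} of a non-zero algebraic number is the rank of the multiplicative group generated by its conjugates. A \emph{base} is a real number $\lambda>1$ which is either a rational integer or a quadratic unit of norm~$1$.
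\end{dfn}

The rank does not change when we take positive powers, and it is zero exactly for roots of unity. It is computable, because the lattice of multiplicative relations among the conjugates is computable~\cite{ge}.

\begin{lem}\label{lem:rank}
A non-zero algebraic integer $\lambda$ which is not a root of unity has rank one if and only if a positive power of $\lambda$ is a rational integer or a quadratic unit. In this case, a positive power of a conjugate of $\lambda$ is a base.
\end{lem}

\begin{proof}
The condition is clearly sufficient. If $\lambda$ has rank one, the conjugates of some power $\mu$ of $\lambda$ generate an infinite cyclic group. The Galois group acts on it by $g\mapsto g^{\pm1}$. So either $\mu\in\ZZ$, or $\mu$ is a quadratic unit with conjugate $\mu^{-1}$. Such a unit is real since it has infinite order. Hence $\mu^2$ or its conjugate is a base.
\end{proof}

Suppose finitely many sequences are given. Let $K$ be a Galois number field containing their eigenvalues and let $G\le K^\times$ be the group generated by the eigenvalues. The exponent of the torsion subgroup of $G$ is called the torsion number in~\cite{knp}, where it is computed from the Smith normal form of the relation lattice. Let $\tau$ be a positive multiple of it. Then
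\[ \Gamma=\{g^\tau\mid g\in G\} \]
is free abelian and stable under the Galois group.

The \emph{sections} of $u$ are the sequences $u(n_0+\tau n+a)$ for $0\le a<\tau$, together with the constant sequences with values $u(0),\dots,u(n_0-1)$. Their eigenvalues lie in $\Gamma$, and the union of their value sets is $u(\NN)$. The repeated eigenvalues of the sections are exactly the numbers $\lambda^\tau$ where $\lambda$ is a repeated eigenvalue of $u$. Indeed, the coefficient of $\lambda^{\tau n}$ in the $a$-th section is
\[ \sum_{\zeta^\tau=1}P_{\zeta\lambda}(n_0+\tau n+a)(\zeta\lambda)^{n_0+a}, \]
and by Vandermonde's determinant the terms of highest degree cannot cancel for every~$a$.

We need two classical theorems. The first is a form of the Skolem--Mahler--Lech theorem.

\begin{thm}[\cite{lech}]\label{thm:sml}
Consider a finite sum $\sum_{\mu\in\Gamma}P_\mu(n)\mu^n$ with polynomials $P_\mu$ over a field containing $K$. If it vanishes for infinitely many $n\in\NN$, then all $P_\mu$ are zero.
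\end{thm}

\begin{thm}[{\cite[Th\'eor\`eme~1]{chevalley}}]\label{thm:chevalley}
Let $G'\le K^\times$ be finitely generated and let $k,q_0\ge1$. There is an integer $q\ge 1$ coprime to $q_0$ such that every $g\in G'$ with $g\equiv1\pmod q$ is a $k$-th power in~$G'$.
\end{thm}

\subsection{Heights}

Let $h$ be the absolute logarithmic Weil height. Fix a basis of $\Gamma$ and let $\norm{g}$ be the maximum norm of the exponent vector of $g\in\Gamma$. The height extends to a norm on $\Gamma\otimes\RR$, so $h(g)$ and $\norm{g}$ bound each other up to computable factors. We put
\[ \delta_K=\frac{\log|\operatorname{disc}K|}{[K:\QQ]},\qquad
R(x)=\frac1{[K:\QQ]}\sum_{\operatorname{ord}_{\mathfrak p}(x)\ne0}\log\mathrm N\mathfrak p\quad(x\in K^\times). \]
We have $R(xy)\le2h(x)+R(y)$, and $R$ is bounded on $\Gamma$ by a computable number $R_\Gamma$.

\begin{thm}[{\cite[Theorem~2.1]{baccetti}}]\label{thm:vojta}
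There is a computable function $C_0\colon\NN\to\NN$ with the following property. Let $k\ge\max(s,[K:\QQ])$ and $H\ge0$. Let $x_1,\dots,x_s\in K^\times$ have sum zero, with $h(x_i)\le kH$ for all $i$ and $h(x_i/x_j)\ge H$ for all $i\ne j$. Then
\[ H\le C_0(k)\Bigl(1+\delta_K+\sum_{i=1}^sR(x_i)\Bigr). \]
\end{thm}

In~\cite{baccetti} this is derived from the arithmetic Jacobian theorem of~\cite{openai}. Both papers are recent preprints with accompanying Lean formalizations. We use the statement as given there.

\section{Linear equations in recurrence sequences}\label{sec:equations}

All constants in this section, including those implied by $O(\cdot)$, are computable. We first bring Theorem~\ref{thm:vojta} into the usual form of a height bound for unit equations.

\begin{lem}\label{lem:height}
For every $s\ge2$ we can compute a number $C$ with the following property. Let $\sum_{i=1}^sa_ig_i=0$ be minimal, where $g_i\in\Gamma$ and $a_i\in K^\times$. If $B\ge1$ and $h(a_i)\le B$ for all $i$, then $h(g_i/g_j)<CB$ for all $i,j$.
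\end{lem}

\begin{proof}
Let $c=1+\delta_K+sR_\Gamma+6s^2$ and $k_0=\max(s,[K:\QQ])$. Choose integers
\[ k_{t+1}>\max\bigl(12sk_t,\;2ck_tC_0(4k_t)\bigr) \]
and put $C=k_{s^2}$. We may assume $g_1=1$. Suppose that $D=\max h(g_i/g_j)\ge CB$.

For some $t<s^2$, none of the distances $h(g_i/g_j)$ lies in $(D/k_{t+1},D/k_t]$. Let $B'=D/k_{t+1}\ge B$ and $H=D/(2k_t)\ge6sB'$. Having distance at most $B'$ is then an equivalence relation with at least two classes. The sum over a class is non-zero by minimality. It has the form $x=ag_i$ with $h(a)\le s(B+B')+\log s\le3sB'$. Hence
\[ h(x)\le2D=4k_tH,\qquad R(x)\le6sB'+R_\Gamma, \]
and the quotient of the sums over two different classes has height at least $2H-6sB'\ge H$. Theorem~\ref{thm:vojta} gives $H\le C_0(4k_t)cB'<H$, a contradiction.
\end{proof}

A \emph{term} is an expression $P(n)\mu^n$ with $\mu\in\Gamma$ and $0\ne P\in K[X]$, where $P$ is constant if $\mu=1$. If no repeated eigenvalue is a root of unity, every section is a sum of terms. We fix $s+1$ terms and consider the equation
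\begin{equation}\label{eq:main}
\sum_{i=0}^sP_i(n_i)\mu_i^{n_i}=0,\qquad n_0,\dots,n_s\in\NN.
\end{equation}
The \emph{size} of a solution is the largest $n_i$ with $\mu_i\ne1$, or $0$ if there is none.

\begin{lem}\label{lem:ray}
Let $s\ge1$. We can compute a number $C$ with the following property. If \eqref{eq:main} has a minimal solution of size $N>C$, then $\mu_i=\gamma^{e_i}$ for some $\gamma\in\Gamma\setminus\{1\}$ and positive integers $e_0,\dots,e_s$, and $|e_in_i-e_0n_0|\le C\log N$ for all~$i$.
\end{lem}

\begin{proof}
Let $N=n_k$ with $\mu_k\ne1$. Lemma~\ref{lem:height} gives
\begin{equation}\label{eq:laurent}
\norm{\mu_i^{n_i}/\mu_k^N}=O(\log N)\quad\text{for all }i.
\end{equation}
If $\mu_i$ is not a positive multiple of $\mu_k$ in $\Gamma\otimes\RR$, the left side is at least a positive constant times $N$, and $N$ is bounded. Otherwise we take for $\gamma$ the primitive element of $\Gamma$ on the common ray.
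\end{proof}

Apart from the computability of the constant, \eqref{eq:laurent} is a case of Laurent's theorem~\cite{laurent} on polynomial-exponential equations. So the existence of $C$ in Lemma~\ref{lem:ray} does not depend on Theorem~\ref{thm:vojta}.

\begin{ex}\label{ex:exotic}
The solutions of $n2^n=2^m$ are $(n,m)=(2^e,2^e+e)$ with $e\in\NN$. They do not form a Presburger set, and the logarithm in Lemma~\ref{lem:ray} is needed. Exponential families of this kind are well known, see~\cite{ss}.
\end{ex}

The next lemma shows that such families require rank one. Its proof eliminates the index between the equation and one of its Galois conjugates.

\begin{lem}\label{lem:offsets}
Let $\mu_i=\gamma^{e_i}$ as in Lemma~\ref{lem:ray}. Suppose that all $P_i$ are constant or that $\gamma$ has rank at least two. Then we can compute a bound for the numbers $|e_in_i-e_0n_0|$ which holds for all minimal solutions of~\eqref{eq:main}.
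\end{lem}

\begin{proof}
For constant $P_i$ this is Lemma~\ref{lem:height}. Otherwise there is an automorphism $\sigma$ of $K$ such that $\gamma$ and $\gamma'=\sigma(\gamma)\in\Gamma$ are multiplicatively independent. Put $m=e_0n_0$, $d_i=e_in_i-m$ and $D=\max|d_i|$. We may assume $D\ge2$.

Let $Q\ge3$ be an integer to be chosen later. The implied constants below do not depend on $Q$. By Dirichlet's approximation theorem there are integers $1\le k\le Q^s$ and $c_i$ with $|kd_i/D-c_i|\le1/Q$. Then $c_0=0$ and $\max|c_i|=k$. With $b=\lfloor D/k\rfloor$ and $r_i=d_i-c_ib$ we have $|r_i|\le(b+1)/Q+k$. The polynomial
\[ \Phi(X,Y)=\sum_{i=0}^sP_i\Bigl(\frac{X+d_i}{e_i}\Bigr)\gamma^{r_i}Y^{c_i}\in K[X,Y^{\pm1}] \]
vanishes at $(m,\gamma^b)$. It has $O(1)$ monomials and degree $O(1)$ in $X$. Its coefficients have height $O(B)$, where $B=b/Q+Q^s+\log D$.

Since the $c_i$ are not all equal, the coefficient of $Y^{c_i}$ in $\Phi(m,Y)$ is a non-zero multiple of a proper subsum of~\eqref{eq:main}. By minimality it is non-zero. Let $\Psi$ be obtained from $\Phi$ by dividing out the monic greatest common divisor of its coefficients in $K[X]$. This divisor does not vanish at $m$, and $m$ is rational. Therefore
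\[ \Psi(m,\gamma^b)=0\quad\text{and}\quad\Psi^\sigma(m,\gamma'^{\,b})=0. \]
Let $\Theta(Y,Z)$ be the resultant of $\Psi(X,Y)$ and $\Psi^\sigma(X,Z)$ with respect to $X$, or $\Theta=\Psi$ if $X$ does not occur in $\Psi$. A common irreducible factor of these two polynomials would lie in $K[X]$ up to a unit, which we have excluded. So $\Theta\ne0$ and $\Theta(\gamma^b,\gamma'^{\,b})=0$. As the degrees in $X$ are bounded, $\Psi$ and $\Theta$ also have $O(1)$ monomials with coefficients of height $O(B)$.

We apply Lemma~\ref{lem:height} to a minimal vanishing subsum of $\Theta(\gamma^b,\gamma'^{\,b})$. Because $\gamma$ and $\gamma'$ are independent, the quotient of two different monomials is the $b$-th power of an element of $\Gamma\setminus\{1\}$. Hence
\[ b\le C_1(b/Q+Q^s+\log D) \]
with $C_1$ independent of $Q$. We choose $Q\ge2C_1$. Together with $D\le Q^s(b+1)$, this bounds~$D$.
\end{proof}

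\begin{thm}\label{thm:presburger}
Suppose that $\mu_i$ has rank at least two whenever $P_i$ is not constant. Then the solutions of \eqref{eq:main} form a Presburger set, and we can compute it.
\end{thm}

\begin{proof}
It suffices to compute, for every subset of the terms, a Presburger set of solutions of the corresponding equation which contains all minimal solutions. We then take the union over all partitions of the terms.

For a single term, the solutions are the roots of $P_i$ in $\NN$. For several terms, the indices with $\mu_i=1$ are irrelevant, and the solutions of size at most the constant of Lemma~\ref{lem:ray} are found by a finite search. For the other minimal solutions, Lemma~\ref{lem:offsets} leaves finitely many possibilities for the numbers $d_i=e_in_i-e_0n_0$. For each of them, the equation becomes a polynomial equation in $e_0n_0$. It either holds identically or has a computable finite set of solutions.
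\end{proof}

We also need that sums of terms take few values.

\begin{lem}\label{lem:sparse}
The set of integers of the form $\sum_{i=0}^sP_i(n_i)\mu_i^{n_i}$ has density zero.
\end{lem}

\begin{proof}
Let $z$ be such an integer with $0<|z|\le X$. Subtract $z$ from the sum and take a minimal vanishing subsum containing $-z$. Let $N$ be the largest index in this subsum with $\mu_i\ne1$, or $0$ if there is none. Lemma~\ref{lem:height} gives $N=O(\log X+\log(N+2))$, so $N=O(\log X)$. Since $z$ is determined by the other summands of the subsum, there are $O((\log X)^{s+1})$ possibilities for~$z$.
\end{proof}

\section{Repeated eigenvalues of rank one}\label{sec:rankone}

In this section $\lambda$ is a base and $\OO$ is the ring of integers of $\QQ(\lambda)$, identified with $\ZZ$ or $\ZZ^2$ as a group. We speak of the \emph{integer case} and the \emph{unit case}. A bar denotes conjugation, which is the identity in the integer case. Since the absolute norm of $\lambda^a-1$ increases strictly with $a\ge0$, we have
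\begin{equation}\label{eq:div}
\lambda^a-1\mid\lambda^b-1\ \text{ in }\OO[\lambda^{-1}]\iff a\mid b\qquad(a,b\in\ZZ).
\end{equation}
We first define the pairs $(\lambda^n,n\lambda^n)$ from the value set of a sequence. Then we translate polynomial equations into divisibilities, and these into linear equations between such pairs.

\subsection{Recovering the closed form}

\begin{lem}\label{lem:recover}
Let $u$ have a repeated eigenvalue of rank one and none of rank zero, and let $U=u(\NN)$. Then there is a base $\lambda$ with the following property. Given $N\ge1$, we can compute an existential formula which defines in $(\ZZ,+,0,1,U)$ a set
\[ E_N=\{(\lambda^{Nn},n\lambda^{Nn})\mid n\in I_N\}\subseteq\OO^2\quad\text{with}\quad\NN\subseteq I_N\subseteq\ZZ. \]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:rank} we can choose $\tau$ such that some section $v$ of $u$ has a base $\lambda$ as a repeated eigenvalue. Let the minimal recurrence of $v$ have order $\ell$ and constant coefficient $\pm q_0\neq 0$. A solution $x=(x_j)_{j\in\NN}$ of this recurrence has a closed form. We write $A_x(j)\lambda^j$ for the summand which belongs to $\lambda$. The coefficients of the polynomial $A_x$ are $K$-linear in $x_0,\dots,x_{\ell-1}$, and its degree is at most that of $P=A_v$.

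Let $\varphi_k(x_0,\dots,x_{\ell-1})$ be the existential formula which says that, for all $j\le k$, we have $x_j\in U$ and $x_j\equiv v(j)$ modulo every $q\le k$ coprime to $q_0$. We claim that for some $k$ every solution of $\varphi_k$ satisfies
\begin{equation}\label{eq:shape}
A_x(X)=\lambda^nP(X+n)\quad\text{for some }n\in\ZZ.
\end{equation}
Suppose not. We pass to a non-principal ultrapower, marked by a star. There we obtain a solution $(x_j)_{j\in\NN}$ with entries in ${}^*U$ such that \eqref{eq:shape} fails for all $n\in{}^*\ZZ$, and such that $x_j\equiv v(j)$ modulo every standard $q$ coprime to $q_0$. We allow ourselves to replace $q_0$ by a multiple, so that finitely many standard non-zero numbers become invertible modulo these $q$. Then $A_x\equiv P$ modulo all of them, and in particular $\deg A_x=\deg P$. We derive a contradiction in three steps.

\emph{Many indices are at finite distance.} Write $x_j=v_j(n_j)$ with a section $v_j$ and $n_j\in{}^*\NN$. Call a term of $x_j$ with eigenvalue $\mu$ \emph{large} if $\mu\ne1$ and $n_j$ is infinite. If there is no large term, all $x_j$ are standard. Then $x=v$ and \eqref{eq:shape} holds. So there is a large term.

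Call large terms of $x_j$ and $x_{j'}$ equivalent if their eigenvalues are $\gamma^e$ and $\gamma^{e'}$, where $\gamma\in\Gamma$ and $e,e'>0$, and $en_j/(e'n_{j'})$ is infinitely close to $1$. Fix an equivalence class. Each $x_j$ has at most one term in it. Let $y_j$ be this term, or $0$ if there is none. Expand an instance of the recurrence for $x$ into terms. By Lemma~\ref{lem:ray}, a minimal vanishing subsum which meets the class is contained in it. Thus $(y_j)$ is a non-zero solution of the recurrence.

The number $\gamma$ is an algebraic integer of infinite order, so we can embed $K$ in $\CC$ with $|\gamma|>1$. Divide $(y_j)$ by an entry of largest modulus among $y_0,\dots,y_{\ell-1}$ and take standard parts. This gives a non-zero complex solution $w$ of the recurrence, which has finitely many zeros by Theorem~\ref{thm:sml}. Choose $J\subseteq\NN$ of positive upper density on which $w(j)\ne0$, the section $v_j=\tilde v$ is fixed, and the eigenvalue $\mu$ of $y_j$ is fixed. Let $j_1=\min J$, $n=n_{j_1}$ and $\delta_j=n_j-n$, and scale $w$ so that $w(j_1)=1$. For $j\in J$, the quotient $y_j/y_{j_1}$ is $\mu^{\delta_j}$ times a factor infinitely close to $1$. Hence $\delta_j\in\ZZ$ and
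\begin{equation}\label{eq:w}
w(j)-\mu^{\delta_j}=0\qquad(j\in J).
\end{equation}

\emph{The distances are linear in $j$.} After applying a $K$-linear projection $\CC\to K$, we may assume that $w$ takes values in $K$. So $w$ is a sum of terms, and $\mu^{\delta_j}=(\mu^{\pm1})^{|\delta_j|}$ is a term as well. For large $j$, the terms of $w(j)$ are non-zero, and by Lemma~\ref{lem:ray} no two of them lie in the same minimal vanishing subsum of \eqref{eq:w}. Therefore $w(j)=W(j)\nu^j$ is a single term, and $W(j)\in\Gamma$ for $j\in J$. As $\Gamma$ has only $(\log X)^{O(1)}$ elements of height $O(\log X)$ and $J$ has positive upper density, $W$ is constant. Thus $\mu^{\delta_j}=\nu^{j-j_1}$, which means that $\delta_j=\rho(j-j_1)$ on $J$ for some $\rho\in\QQ$.

Now $x_j=\tilde v(n+\rho(j-j_1))$ for $j\in J$. Let $b$ be the denominator of $\rho$. Both sides are exponential polynomials in $(j-j_1)/b$ over ${}^*K$, so they agree termwise by Theorem~\ref{thm:sml}. Since $A_x\ne0$, we have $\rho\ne0$, and $\tilde v$ has an eigenvalue $\eta$ with
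\[ \eta^{\rho b}=\lambda^b,\qquad A_x(X)=\eta^nS(n+\rho X) \]
for a standard polynomial $S\in K[X]$.

\emph{The congruences determine $S$.} Comparing leading coefficients in $A_x\equiv P$ gives a standard $\alpha\in K^\times$ with $\eta^n\equiv\alpha$ modulo all $q$ coprime to $q_0$. Let $G'=\langle\eta,\alpha\rangle$. By Theorem~\ref{thm:chevalley}, $\eta^n/\alpha$ is a $k$-th power in ${}^*G'$ for every standard $k$. So the class of $\alpha$ in the finitely generated group $G'/\langle\eta\rangle$ is divisible, and hence trivial. Write $\alpha=\eta^a$ with $a\in\ZZ$. Since $\eta$ has infinite order, $n-a$ is divisible by every standard positive integer.

It follows that the standard polynomial $\eta^aS(a+\rho X)$ is congruent to $P$ modulo all our $q$, so it equals $P$. With $n'=(n-a)/\rho\in b\,{}^*\ZZ$ we get $A_x(X)=\lambda^{n'}P(X+n')$. This contradiction proves the claim.

Fix $k$ as in the claim. The sequence $v$ is purely periodic modulo integers coprime to $q_0$. So there is an $M\ge1$ such that $(v(n),\dots,v(n+\ell-1))$ satisfies $\varphi_k$ for all $n\in M\NN$. As $\deg P\ge1$, the two leading coefficients in \eqref{eq:shape} express $(\lambda^n,n\lambda^n)$ as a linear function of $x_0,\dots,x_{\ell-1}$. We obtain an existentially definable set $E\subseteq\OO^2$ of pairs $(\lambda^n,n\lambda^n)$ which contains those with $n\in M\NN$. By \eqref{eq:div}, the sets
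\[ E_N=\{(y,z)\in\OO^2\mid(y,MNz)\in E,\ y\equiv1\bmod(\lambda^{MN}-1)\} \]
have the required form for the base $\lambda^M$. The numbers $k$ and $M$ are fixed, so the formulas are computable from~$N$.
\end{proof}

\subsection{Arithmetic by divisibility}

We consider unknowns $e_1,\dots,e_p$ which range over $\NN$ in the integer case and over $\ZZ$ in the unit case. A \emph{form} is an expression
\[ b_0+\sum_kb_k\lambda^{e_k}\qquad\text{or}\qquad b_0+\sum_k\bigl(b_k\lambda^{e_k}+\bar b_k\lambda^{-e_k}\bigr), \]
respectively, with $b_0\in\ZZ$ and $b_k\in\OO$. Forms take values in $\ZZ$.

\begin{dfn}
A \emph{divisibility system} consists of finitely many \emph{definitions} $e_i=F$, divisibilities $F\mid F'$ and inequations $e_i\ne0$, where $F$ and $F'$ are forms. A solution is \emph{positive} if the left side of every divisibility is positive.
\end{dfn}

We keep the coefficients of a system fixed when we replace $\lambda$ by a power of $\lambda$. In the integer case let $s(a)=\lambda^a-1$ and $\kappa=2$. In the unit case let $s(a)=\sqrt\Delta\,(\lambda^a-\lambda^{-a})$ and $\kappa=3$, where $\Delta$ is the discriminant of $\OO$. Put $r(a)=s(2a)-2s(a)$. Congruences of the following kind are classical in work on Hilbert's tenth problem~\cite{matiyasevich}. Dong~\cite{dong} uses a polynomial version of them for linear equations with monomial constraints.

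\begin{lem}\label{lem:congruences}
Let $a,b,d,x$ lie in the range of the unknowns, with $d\ne0$, and let $Q=r(d)/s(d)$.
\begin{enumerate}
\item We have $s(a)\mid s(b)$ if and only if $a\mid b$.
\item The number $Q$ is an integer with $Q\ge\lambda^{|d|}-2$. The quotients $s(dx)/s(d)$ and $r(dx)/r(d)$ are integers congruent modulo $Q$ to $x$ and $x^\kappa$, respectively.
\item The product $r(d)Q$ equals $s(3d)-3s(2d)+3s(d)$ in the integer case and $s(3d)-4s(2d)+5s(d)$ in the unit case.
\end{enumerate}
\end{lem}

\begin{proof}
The first part follows from \eqref{eq:div}, and the third by expanding. Let $t=\lambda^d$. Then $Q=t-1$ in the integer case and $Q=t+t^{-1}-2$ in the unit case. The two quotients are polynomials in $t$, respectively symmetric Laurent polynomials in $t$, with integer coefficients. So they are integer polynomials in $Q$. Their constant terms are their values at $t=1$, which are $x$ and~$x^\kappa$.
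\end{proof}

\begin{lem}\label{lem:h10}
From a multivariate polynomial $\Pi$ over $\ZZ$ we can compute a divisibility system and a number $N_0$ such that the following holds for every base $\lambda^N$ with $N\ge N_0$. If the system has a solution, then $\Pi$ has an integer zero. If $\Pi$ has an integer zero, then the system has a positive solution.
\end{lem}

\begin{proof}
Write each variable of $\Pi$ as a difference of two new ones, move the negative monomials of $\Pi=0$ to the other side, and add $1$ to both sides. Introduce variables for all intermediate sums and products. Express products by squares, using $2xy+x^2+y^2=(x+y)^2$. The polynomials $(X+j)^\kappa$ with $0\le j\le\kappa$ span all polynomials of degree at most $\kappa$. So $y=x^2$ is a linear equation in the $\kappa$-th powers of further variables $x+j$ and $y+j$. We arrive at a system in integers $x_0=1,x_1,x_2,\dots$ with equations
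\begin{equation}\label{eq:diagonal}
\sum_i\beta_ix_i=0\qquad\text{and}\qquad\sum_i\beta_ix_i^\kappa=0\qquad(\beta_i\in\ZZ).
\end{equation}
For each $x_i$ in an equation of the second kind, we add a variable $x_{i'}$ and the equation $x_{i'}=2x_i$. An integer solution gives a zero of $\Pi$, and a zero of $\Pi$ gives a solution in positive integers.

The divisibility system has unknowns $f,g,a_1,a_2,\dots$. It also has unknowns for the numbers $j,2j,3j,4j,d,2d,3d$ and $b$, which are defined by
\[ j=s(f)-s(g),\qquad d=s(2j)-s(j),\qquad b=(s(2j)-s(j))^2 \]
and by the multiples of the first two equations. After expanding, all right sides are forms. We write $a_0=d$ and require
\[ d\ne0,\qquad s(d)\mid s(a_i),\qquad s(a_i)\mid s(b). \]
For the equations \eqref{eq:diagonal} we require, respectively,
\[ r(d)\ \Big|\ \sum_i\beta_is(a_i)\qquad\text{and}\qquad r(d)Q\ \Big|\ \sum_i\beta_i\bigl(s(a_{i'})-2s(a_i)\bigr). \]
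The left sides are forms by Lemma~\ref{lem:congruences}. Let $B$ bound the sums $\sum_i|\beta_i|$, and choose $N_0$ with $\lambda^{N_0}\ge8(B+2)$. For the bases in question we then have $Q>B|d|^3$ whenever $d\ne0$.

In a solution we have $d\mid a_i\mid d^2$, so $a_i=dx_i$ with integers $|x_i|\le|d|$. By Lemma~\ref{lem:congruences}, the linear equations hold modulo $Q$, and hence exactly. In particular $a_{i'}=2a_i$. Now the same argument applies to the equations of degree~$\kappa$.

Conversely, let positive integers $x_i$ solve \eqref{eq:diagonal} and let $X$ be their product. The sequence $s(n)$ is eventually periodic modulo $X$. So there is a $j_1\ge1$ with $X\mid s(2j)-s(j)$ for all positive multiples $j$ of $j_1$. By the pigeonhole principle there are $f>g\ge0$ for which $j=s(f)-s(g)$ is such a multiple. Then $d>0$ and $x_i\mid d$, and $a_i=dx_i$ gives a positive solution.
\end{proof}

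\subsection{Equations in $\lambda^n$ and $n\lambda^n$}

An \emph{index system} consists of finitely many equations and inequations of the form
\[ \sum_i(\alpha_in_i+\beta_i)\lambda^{n_i}=0\quad(\text{or}\ne0),\qquad\alpha_i,\beta_i\in\OO. \]
This includes the conditions $n_i=n_j$ and $n_i\ne n_j$. As in Example~\ref{ex:exotic}, the equation $m\lambda^m=\sum_kc_k\lambda^{m_k}$ says that $m=\sum_kc_k\lambda^{e_k}$ with $e_k=m_k-m$. We will store all unknowns of a divisibility system as the positions of the digits of a single index $m$.

The next lemma lets us compare digits when the base is large. For $\Phi=\sum_e\phi_et^e\in\OO[t^{\pm1}]$ we call $\sum_e\max(|\phi_e|,|\bar\phi_e|)$ the \emph{length} of $\Phi$.

\begin{lem}\label{lem:digits}
Let $\Phi$ have length at most $L$, where $L\ge1$ and $\lambda>4L^2$.
\begin{enumerate}
\item If $a\in\ZZ$ and $\lambda^a-1$ divides $\Phi(\lambda)$ in $\OO[\lambda^{-1}]$, then $t^a-1$ divides $\Phi$. In particular, $\Phi(\lambda)=0$ implies $\Phi=0$.
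\item If $\Phi(\lambda)=n\in\ZZ$, then $\phi_n=0$. In the integer case, also $\phi_e=0$ for all $e<0$.
\end{enumerate}
\end{lem}

\begin{proof}
A non-zero coefficient has modulus at least $1/L$. If $e$ is the largest exponent of $\Phi\ne0$, then
\begin{equation}\label{eq:top}
|\Phi(\lambda)|\ge\lambda^e(1/L-L/\lambda)\ge\lambda^e/(2L).
\end{equation}
This proves the first part for $a=0$. Otherwise we may assume $a>0$ and reduce the exponents to $0,\dots,a-1$, which does not increase the length. Then $\alpha=\Phi(\lambda)/(\lambda^a-1)$ lies in $\OO$ and $|\alpha|\le2L/\lambda$. In both cases $|\bar\alpha|\le2L$. So $|\alpha\bar\alpha|<1$, which gives $\alpha=0$. By \eqref{eq:top}, the reduced polynomial is zero.

For the second part, suppose $\phi_n\ne0$. For $n\ge0$ this contradicts \eqref{eq:top}. For $n<0$ in the unit case it contradicts \eqref{eq:top} applied to $\bar\Phi(1/t)$. In the integer case, if the smallest exponent were negative, its coefficient would be divisible by $\lambda>L$.
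\end{proof}

\begin{lem}\label{lem:index}
From a divisibility system we can compute finitely many index systems and a number $N_1$ such that the following holds for every base $\lambda^N$ with $N\ge N_1$. If one of the index systems has a solution in $\ZZ$, then the divisibility system has a solution. If the divisibility system has a positive solution, then one of the index systems has a solution in $\NN$.
\end{lem}

\begin{proof}
\emph{Preparation.} We replace each divisibility $F\mid F'$ by the equivalent congruence $e_j\equiv e_l\pmod{e_i}$ between three new unknowns, defined by
\[ (e_i,e_j,e_l)=\begin{cases}(F,\ \pm F',\ 0)&\text{in the integer case,}\\(2F,\ F+F',\ F-F')&\text{in the unit case.}\end{cases} \]
Each choice of the signs will give one index system. We add an unconstrained unknown $e_\rho$ for each congruence, and one further unconstrained unknown $e_\omega$. Let $e_1,\dots,e_p$ be the resulting unknowns. In the unit case we extend the list by $e_{p+k}$, standing for $-e_k$. Then every form reads $F(e)=b_0+\sum_kb_k\lambda^{e_k}$.

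Let $B$ bound $\sum_{k\ge0}\max(|b_k|,|\bar b_k|)$ for all forms that occur, and fix an integer $M>4B+8$. Put $c_k=M^k$ in the integer case. In the unit case put $c_k=M^k(1+\sqrt\Delta)$ and $c_{p+k}=\bar c_k$ for $1\le k\le p$. A non-trivial combination of the $c_k$ with coefficients $\varepsilon_k\in\{-2,\dots,2\}$ is a non-zero element of $M\OO$. Hence, for such coefficients,
\begin{equation}\label{eq:independent}
\sum_k\varepsilon_kc_k=\beta\ \text{ with }\ |\beta|,|\bar\beta|\le4B\quad\Longrightarrow\quad\text{all }\varepsilon_k=0.
\end{equation}
Let $C(e)=\sum_kc_k\lambda^{e_k}$. For a form $F$ and an index $m$ accompanied by indices $m_k$, let $\mathcal E_F(m)$ be the equation
\[ m\lambda^m=b_0\lambda^m+\sum_k(c_k+b_k)\lambda^{m_k}. \]
It says that $m=C(e)+F(e)$ for the vector with entries $e_k=m_k-m$.

\emph{The index system.} It has the following parts.
\begin{enumerate}
\item[(a)] The equation $\mathcal E_0(m)$, and $m_i\ne m$ for each inequation $e_i\ne0$.
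\item[(b)] For each definition $e_i=F$, with new indices $m',m'_k,m'',m''_k$, the equations
\[ \mathcal E_F(m'),\qquad\mathcal E_{2F}(m''),\qquad m'=m_i,\qquad m''=m'_i. \]
\item[(c)] For each congruence $e_j\equiv e_l\pmod{e_i}$, the equation
\[ z_i\lambda^{z_i}-z\lambda^z=c\,(\lambda^{z_j}-\lambda^{z_l})+\sum_\nu\beta_\nu\lambda^{y_\nu}. \]
Here $z=m_\rho$, and $z_i,z_j,z_l$ are the indices $m'_\rho$ attached in (b) to the definitions of $e_i,e_j,e_l$. The $y_\nu$ are new indices. If $e_i$ is defined by $F$, the $\beta_\nu$ are the coefficients of $C+F$ and of $-C$. Finally, $c$ is an integer larger than $B+\sum_\nu|\beta_\nu|$.
\end{enumerate}
None of the coefficients depends on the power of $\lambda$ which is used. So we can compute a bound $L$ for the lengths of all Laurent polynomials below and choose $N_1$ with $\lambda^{N_1}>4L^2$. From now on we write $\lambda$ for $\lambda^N$.

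\emph{From indices to unknowns.} Take a solution in $\ZZ$ and put $e_k=m_k-m$. Then $m=\Phi(\lambda)$ for $\Phi=\sum_kc_kt^{e_k}$. In the integer case, Lemma~\ref{lem:digits} shows that all $e_k\ge0$. In the unit case $m=\bar m$, so $\Phi(t)=\bar\Phi(1/t)$ by the same lemma. Comparing the coefficients of $t^{e_k}$ and using \eqref{eq:independent} gives $e_{p+k}=-e_k$.

Consider a definition $e_i=F$, and put $e'_k=m'_k-m'$ and $e''_k=m''_k-m''$. The integer $e_i=m'-m$ is the value at $\lambda$ of
\[ b_0+\sum_k\bigl((c_k+b_k)t^{e'_k}-c_kt^{e_k}\bigr). \]
By Lemma~\ref{lem:digits}, the coefficient of $t^{e_i}$ vanishes, and \eqref{eq:independent} yields $e'_i=e_i$. Thus $m-2m'+m''=0$, and Lemma~\ref{lem:digits} gives
\[ \sum_k\bigl(c_kt^{e_k}-2(c_k+b_k)t^{e'_k}+(c_k+2b_k)t^{e''_k}\bigr)=0. \]
We apply \eqref{eq:independent} to the coefficient of $t^{e_k}$. No proper non-empty subsum of $1-2+1$ vanishes, so $e_k=e'_k=e''_k$ for every $k$. Therefore $e_i=m'-m=F(e)$, as required.

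It follows that in (c) we have $z_i=z+e_i$, $z_j=z+e_j$ and $z_l=z+e_l$. After division by $\lambda^z$, the left side is $(z+e_i)\lambda^{e_i}-z$. This is congruent to $e_i=F(e)$ modulo $\lambda^{e_i}-1$. By Lemma~\ref{lem:digits},
\[ c\,(t^{e_j}-t^{e_l})+\sum_\nu\beta_\nu t^{y_\nu-z}-b_0-\sum_kb_kt^{e_k}\equiv0\pmod{t^{e_i}-1}. \]
By the choice of $c$, the monomial $ct^{e_j}$ can only cancel if $e_j\equiv e_l\pmod{e_i}$. So $e$ solves the divisibility system.

\emph{From unknowns to indices.} Take a positive solution. In the integer case, choose the signs such that $\pm F'\ge0$. For each congruence put
\[ e_\rho=c\,\frac{\lambda^{e_j}-\lambda^{e_l}}{\lambda^{e_i}-1}. \]
In the integer case this lies in $\NN$. In the unit case it equals $c\,s(F')/s(F)\in\ZZ$. Let $m=C(e)\in\ZZ$. In (b) let $m'=m+e_i$ and $m''=m+2e_i$, and obtain all accompanying indices by adding the $e_k$. Then (a) and (b) hold. In (c) we have $z=m+e_\rho$ and
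\[ (z+e_i)\lambda^{e_i}-z=e_\rho(\lambda^{e_i}-1)+\bigl(C(e)+F(e)\bigr)\lambda^{e_i}-C(e). \]
So (c) holds with indices $y_\nu$ of the form $z+e_i$, $z+e_i+e_k$ and $z+e_k$.

Finally we let $e_\omega$ tend to $+\infty$. Then $m$ is eventually positive and grows exponentially, while all other indices differ from $m$ by $O(e_\omega)$. Hence all indices lie in $\NN$ for large~$e_\omega$.
\end{proof}

\section{Decidability}\label{sec:decidability}

Let $u_1,\dots,u_k$ be integer linear recurrence sequences such that no repeated eigenvalue is a root of unity. We consider the structure
\[ \mathcal Z=(\ZZ,+,0,1,u_1(\NN),\dots,u_k(\NN)). \]

\subsection{A complete axiomatization}

We work with a richer structure $\mathcal M$ of two sorts. It has the value sort $(\ZZ,+,-,0,1)$, the index sort $(\NN,+,<,0,1)$, and the sections of the $u_i$ as functions from indices to values. Clearly $\mathcal Z$ is definable in $\mathcal M$. The back-and-forth argument below follows the pattern used for fields with a small multiplicative group by van den Dries and G\"unayd\i n~\cite{vdg}, see also~\cite{lp}.

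\begin{thm}\label{thm:decidable}
If every repeated eigenvalue has rank at least two, then the theory of $\mathcal M$ is decidable. The sequences may be part of the input.
\end{thm}

\begin{proof}
Let $t(\mathbf n)$ range over the expressions of the value sort whose variables are all indices. These are integer linear combinations of $1$ and of values of sections. By Theorem~\ref{thm:presburger}, we can compute a Presburger formula equivalent to $t(\mathbf n)=0$. Since the sections are effectively eventually periodic modulo any $q\ge1$, the same holds for $q\mid t(\mathbf n)$. Let $T$ consist of the following axioms.
\begin{enumerate}
\item The index sort satisfies Presburger arithmetic.
\item The value sort is a torsion-free abelian group. For each $q\ge1$, every element is congruent modulo $q$ to exactly one of $0,\dots,q-1$.
\item The conditions $t(\mathbf n)=0$ and $q\mid t(\mathbf n)$ are equivalent to the computed formulas.
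\item For all $q\ge1$, $a\in\ZZ$, non-zero integers $b_1,\dots,b_p$ and expressions $t_1,\dots,t_p$,
\[ \forall y_1\dots\forall y_p\,\exists x\ \Bigl(x\equiv a\ (\mathrm{mod}\ q)\ \wedge\ \bigwedge_{l=1}^p\forall\mathbf n\ \ b_lx\ne y_l+t_l(\mathbf n)\Bigr). \]
\end{enumerate}
These axioms hold in $\mathcal M$, the last ones by Lemma~\ref{lem:sparse}. They can be enumerated uniformly in the sequences. So it suffices to show that $T$ is complete.

Take two $\aleph_0$-saturated models of $T$. Call a tuple $\mathbf a$ of values \emph{free} if no non-trivial integer combination of its entries equals some $t(\mathbf m)$, where $\mathbf m$ ranges over all tuples of indices of the model. We say that finite tuples $(\mathbf n,\mathbf a)$ and $(\mathbf n',\mathbf a')$ in the two models \emph{match} if $\mathbf n$ and $\mathbf n'$ have the same Presburger type, $\mathbf a$ and $\mathbf a'$ are free, and $a_i$ and $a'_i$ have the same residue modulo every $q$. The empty tuples match.

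By freeness and the third group of axioms, an element $\sum_ic_ia_i+t(\mathbf n)$ is zero, or divisible by $q$, if and only if its counterpart is. Consider the substructure which consists of the indices generated by $\mathbf n$ and of all values with a non-zero multiple of this form. Matching tuples induce an isomorphism between these substructures.

These isomorphisms can be extended to any further element. An index is added by saturation. Let $x$ be a value. If $(\mathbf a,x)$ is not free, then $x$ belongs to the substructure after finitely many indices have been added. If $(\mathbf a,x)$ is free, the fourth group of axioms and saturation give an $x'$ with the same residues such that $(\mathbf a',x')$ is free. The same holds with the models exchanged. Hence they are elementarily equivalent, and $T$ is complete.
\end{proof}

\subsection{The dichotomy}

\begin{thm}\label{thm:undecidable}
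If some $u_i$ has a repeated eigenvalue of rank one, then the existential theory of $(\ZZ,+,0,1,u_i(\NN))$ is undecidable.
\end{thm}

\begin{proof}
Let $\lambda$ be the base from Lemma~\ref{lem:recover}. Given a polynomial $\Pi$, we apply Lemmas~\ref{lem:h10} and~\ref{lem:index} and let $N=\max(1,N_0,N_1)$. An index system for the base $\lambda^N$ is linear over $\OO$ in the pairs $(\lambda^{Nn},n\lambda^{Nn})$. Using the formula for $E_N$, we can therefore compute an existential sentence which says that one of our index systems has a solution in $I_N$. Since $\NN\subseteq I_N\subseteq\ZZ$, this sentence is true if and only if $\Pi$ has an integer zero. The latter is undecidable by the theorem of Davis, Putnam, Robinson and Matiyasevich~\cite{matiyasevich}.
\end{proof}

From Section~\ref{sec:equations}, this proof uses only the existence of the constant in Lemma~\ref{lem:ray}. It is therefore independent of Theorem~\ref{thm:vojta}. Combining Theorems~\ref{thm:decidable} and~\ref{thm:undecidable} with Lemma~\ref{lem:rank}, we obtain the main result.

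\begin{thm}\label{thm:main}
Let $u_1,\dots,u_k$ be integer linear recurrence sequences such that no repeated eigenvalue is a root of unity. The following are equivalent.
\begin{enumerate}
\item The first-order theory of $(\ZZ,+,0,1,u_1(\NN),\dots,u_k(\NN))$ is decidable.
\item Its existential theory is decidable.
\item No repeated eigenvalue of any $u_i$ has a positive power which is a rational integer or a quadratic unit.
\end{enumerate}
\end{thm}

In particular, the theory of $\mathcal Z$ is decidable as soon as this holds for each predicate separately.

\begin{ex}
The theory of $(\ZZ,+,0,1,2^\NN,3^\NN)$ is decidable. It remains decidable if we add the powers of finitely many further integers, the Fibonacci numbers $F_n$, and the numbers $n\operatorname{Re}\bigl((2+\mathrm i)^n\bigr)$. The last sequence has the repeated eigenvalues $2\pm\mathrm i$, which have rank two.
\end{ex}

\begin{ex}
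The Cullen numbers $n2^n+1$ have the repeated eigenvalue $2$. The numbers $nF_n$ have the golden ratio as a repeated eigenvalue. The numbers $n\operatorname{Re}\bigl((1+\mathrm i)^n\bigr)$ have the repeated eigenvalue $1+\mathrm i$, and $(1+\mathrm i)^4=-4$. Each of these three sets alone gives an expansion of $(\ZZ,+,0,1)$ with an undecidable existential theory, although the expansion is superstable by~\cite{cl}.
\end{ex}

\section{Outlook}

Theorem~\ref{thm:main} does not cover sequences with a root of unity as a repeated eigenvalue. The sequence $u(n)=n$ is of this kind, and its value set defines the order. A classification without our hypothesis would thus include all expansions of Presburger arithmetic by recurrence sequences. It would have a different shape, because two predicates which are harmless separately can then give an undecidable theory together~\cite{hs}.

We obtain no complexity bound, since both the constant in Theorem~\ref{thm:vojta} and our decision procedure come from a search for proofs. It would be interesting to know the complexity of the theory of $(\ZZ,+,0,1,2^\NN,3^\NN)$. On the undecidable side, one may ask for the smallest number of unknowns for which systems of linear equations and inequations in the numbers $n2^n$ admit no algorithm.

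\end{document}
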